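\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\bf Remark}
\newtheorem{example}[thm]{\bf Example}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\def\NN{\mathbb N}
\def\mm{\mathfrak m}
\def\nn{\mathfrak n}
\def\pp{\mathfrak p}
\def\KK{\mathcal K}

\begin{document}
\title{Symbolic Depth Functions and Counter Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine, over every field, which functions occur as the depth function of the symbolic powers of a homogeneous ideal. They need not be eventually periodic, and no algorithm decides whether all the symbolic powers of an ideal are Cohen--Macaulay.
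\end{abstract}

\section{Introduction}

Let $S$ be a polynomial ring over a field $K$ and $I\subseteq S$ a homogeneous ideal. The depth of the ordinary powers of $I$ is well understood. It is eventually constant by Brodmann \cite{Br}, and H\`a, Nguyen, Trung and Trung \cite{HNTT} showed that this is the only restriction. For the symbolic powers $I^{(m)}$ the first complete result concerns Stanley--Reisner ideals. Varbaro \cite{Va} and Minh and Trung \cite{MT} proved that matroids are exactly the complexes for which every $S/I^{(m)}$ is Cohen--Macaulay, and by Terai and Trung \cite{TT} it suffices to test $m=3$. Varbaro's proof rests on the fact that the symbolic Rees algebra of a monomial ideal is noetherian \cite{HHT}. Whenever that algebra is noetherian, $\depth S/I^{(m)}$ is eventually periodic. Nguyen and Trung \cite{NT} realized every eventually periodic positive function, over a purely transcendental extension of $K$, and they left open whether any other function occurs. So two questions remain:

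\smallskip
{\it Which functions have the form $m\mapsto\depth S/I^{(m)}$? Can one recognize the ideals all of whose symbolic powers are Cohen--Macaulay?}
\smallskip

We answer both. {\it A positive function is a symbolic depth function over $K$ if and only if it is bounded and its superlevel sets are described by the solvability of linear systems over $K$ that can be written down in space $O(\log m)$} (Theorem \ref{main}). For instance, over any field there is an ideal such that $S/I^{(m)}$ is Cohen--Macaulay exactly when $m$ is prime. The second answer is negative (Corollary \ref{undec}): {\it no algorithm decides whether all the symbolic powers of a given ideal are Cohen--Macaulay, even for primary ideals with $\dim S/I=2$.}

The proof encodes the computations of a counter machine in one graded piece of $S/I^{(m)}$, and keeps all the other pieces free over a Noether normalization. Writing configurations of a machine as monomials goes back to Mayr and Meyer \cite{MM}. Here the zero tests are obtained by gluing linear spaces which collide along a divisor. The idea of making the depth depend on a single containment is used for monomial ideals in \cite{NT}. A different asymptotic question on symbolic powers, that of Herzog, Hoa and Trung on their regularity, was recently answered in the negative in \cite{Reg}.

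\section{The result}

This section contains the classification, its proof and its consequences.

\subsection{Definition of the basic objects}

Our reference for commutative algebra is \cite{BH}. Throughout, $K$ is an arbitrary field and $S$ denotes a standard graded polynomial ring over $K$, with irrelevant ideal $\mm$. The zero module is given projective dimension $0$. For a proper homogeneous ideal $I\subseteq S$, let $W$ be the set of elements of $S$ that are nonzerodivisors on $S/I$, and put $I^{(m)}=I^mS_W\cap S$. If $\mm$ is not associated to $S/I$, the function
\[ m\longmapsto \depth S/I^{(m)}\qquad (m\geq 1)\]
takes positive values. We call it a {\it symbolic depth function over $K$}. Defining symbolic powers through the minimal primes, as in \cite{NT}, gives the same class of functions: replace $I$ by the intersection of its minimal primary components.

Consider a function of $m$ and of finitely many further integers bounded by a polynomial in $m$. We say that it is computable {\it in logarithmic space} if a deterministic Turing machine computes it from the binary expansions of its arguments using $O(\log(m+1))$ cells. A sequence of matrices $(U_m)_{m\geq1}$ over a ring is {\it uniform} if
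\begin{itemize}
\item all the entries belong to one finite subset of the ring, and the size of $U_m$ is bounded by a polynomial in $m$;
\item the size of $U_m$ and its $(i,j)$ entry are computable in logarithmic space.
\end{itemize}
A set $X\subseteq\NN_{\geq1}$ is {\it $K$-testable} if there are uniform sequences $(U_m)$, $(V_m)$, $(T_m)$ of matrices over $K$, of compatible sizes, such that
\[ m\in X\iff V_m(\ker U_m)\subseteq \im T_m .\]
In words, $m\in X$ if and only if the system $T_m\zeta=V_m\xi$ is solvable whenever $U_m\xi=0$. Problems of this kind are studied in complexity theory, see \cite{ABO}.

\subsection{Statement and proof}

The main result is the following.

\begin{thm}\label{main}
A function $\phi:\NN_{\geq1}\to\NN_{\geq1}$ is a symbolic depth function over $K$ if and only if $\phi$ is bounded and the set $\{m:\phi(m)\geq j\}$ is $K$-testable for every $j$.

In that case, for any integer $d\geq\max\phi$, the function $\phi$ is realized by an ideal $I$ with $\dim S/I=d$ which is primary to an ideal generated by variables.
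\end{thm}

\begin{remark}\label{logspace}
If membership in $X$ is decidable in logarithmic space, then $X$ is $K$-testable for every $K$: take $U_m=T_m=(0)$, and $V_m=(0)$ or $(1)$ according as $m\in X$ or not. Hence every bounded positive function computable in logarithmic space is a symbolic depth function over every field. This includes all eventually periodic positive functions.
\end{remark}

\begin{remark}
In the other direction, Gaussian elimination shows that a symbolic depth function over $\mathbb Q$ or $\mathbb F_p$ is computable in time polynomial in $m$. So not every bounded computable function occurs.
\end{remark}

We begin with the algebraic part of the construction. Let $B=K[b_1,\dots,b_n]$, let $y=\{y_1,\dots,y_l\}$ be further variables, and let $e_1,\dots,e_s$ be the basis of $B[y]^s$. Each $b_i$ and each $y_j$ has weight $1$, and each $e_q$ is given a weight in $\NN$. A {\it system} is a finite list of pairs $(c_\rho,Y_\rho)$, where $c_\rho\in B[y]^s$ is weighted homogeneous and linear in $y$, and $Y_\rho\subseteq y$. Pairs with $c_\rho=0$ are discarded. For $N\geq1$ a system defines the finitely generated graded $B$-module
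\[ M(N)=B[y]^s_N\Big/\sum_\rho c_\rho\, B[Y_\rho]_{N-1},\]
where the subscripts denote the degree in $y$. Note that $c_\rho$ is multiplied only by polynomials in $Y_\rho$, so $\bigoplus_N M(N)$ is in general not a $B[y]$-module.

\begin{prop}\label{thekey}
For every system there are a polynomial ring $S$ and a homogeneous ideal $I\subseteq S$, primary to an ideal generated by variables, such that $\dim S/I=n+1$ and
\[\depth S/I^{(m)}=n+1-\pd_B M(3m)\qquad\text{for all }m\geq1.\]
\end{prop}

\begin{proof}
Let $A=B[a]$, where $a$ is a new variable of weight $1$, and let $L$ be the fraction field of $A$. Add to the system the pairs $(ay_je_q,\,y)$ for all $j$ and $q$, and number the enlarged list by $\rho=1,\dots,r$. Now the elements $c_\rho$ span the $L$-vector space $L[y]^s_1$.

\smallskip
{\it Step 1: gluing.} Take variables $x_{ij}$, with $0\leq i\leq r$ and $1\leq j\leq l$. Define $L$-algebra maps $p_0,\dots,p_r:L[x]\to L[y]$ by
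\[p_0(x_{0j})=y_j,\qquad p_\rho(x_{\rho j})=ay_j,\qquad p_\rho(x_{0j})=y_j\ \text{ if }y_j\in Y_\rho\qquad(1\leq\rho\leq r),\]
all the other values on the variables being zero. The linear forms
\[u_{\rho j}=x_{\rho j}/a,\qquad u_{0j}=x_{0j}-\sum_{\rho\,:\,y_j\in Y_\rho}u_{\rho j}\]
are a basis of $L[x]_1$, and $p_i(u_{i'j})$ equals $y_j$ if $i=i'$ and $0$ otherwise. We call $\{u_{i1},\dots,u_{il}\}$ the $i$th block. A monomial in the $u_{ij}$ is {\it mixed} if it involves at least two blocks. Consider the graded subalgebra
\[C=\{f\in L[x]: p_0(f)=p_1(f)=\dots=p_r(f)\}.\]
It contains the mixed monomials and the forms $v_j=\sum_iu_{ij}$. In particular $p_0:C\to L[y]$ is surjective. We claim that
\begin{equation}\label{eq1}
C_3\,L[x]_1=L[x]_4 .
\end{equation}
A mixed monomial of degree $4$ has a mixed divisor of degree $3$, so it lies in the left-hand side. Any other monomial has the form $\mu u$, where the cubic monomial $\mu$ and the variable $u$ belong to the same block $i$. Let $\mu^*\in C_3$ be obtained from $\mu$ by replacing each $u_{ij}$ with $v_j$. Then $\mu^*u-\mu u$ is a sum of mixed monomials, and \eqref{eq1} follows.

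Take further variables $z_1,\dots,z_r$ and set
\[\Theta:\bigoplus_\rho L[x]z_\rho\longrightarrow L[y]^s,\qquad \sum_\rho f_\rho z_\rho\longmapsto\sum_\rho p_\rho(f_\rho)\,c_\rho .\]
The kernel $D$ of $\Theta$ is a $C$-module, which we grade by the degree in $x$. We claim that
\begin{equation}\label{eq2}
C_3\,D_e=D_{e+3}\qquad\text{for } e\geq2 .
\end{equation}
The ideal $\pp_\rho=\ker p_\rho$ is generated by linear forms, and $\pp_\rho z_\rho\subseteq D$. For $e\geq 2$, equation \eqref{eq1} gives
\[C_3(\pp_\rho)_e=(\pp_\rho)_1\,C_3\,L[x]_{e-1}=(\pp_\rho)_{e+3}.\]
So it is enough to check \eqref{eq2} in $D/\bigoplus_\rho\pp_\rho z_\rho$. This quotient is the module of $L[y]$-syzygies of $c_1,\dots,c_r$, on which $C$ acts through $p_0$. The $c_\rho$ generate $(y)L[y]^s$, which has a linear resolution. Hence their syzygies are generated by syzygies with coefficients of degree at most $1$, and \eqref{eq2} follows.

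\smallskip
{\it Step 2: the ideal over $L$ and its powers.} In $L[x,z]$ put $\nn=(x,z)$ and
\[J=(C_3)+(D_2)+(z)^2\nn .\]
This ideal is generated by cubics, and it is bigraded by the degrees in $x$ and in $z$. We have $J\nn=\nn^4$. Indeed, in bidegree $(4,0)$ this is \eqref{eq1}. In bidegree $(3,1)$ it follows from $L[x]_3=C_3+(\pp_\rho)_3$ and $(\pp_\rho)_3z_\rho\subseteq L[x]_1D_2$. In $z$-degree at least $2$ it is clear. Therefore $J^m$ contains
\[J^m\nn=\nn^{3m+1}\qquad\text{and}\qquad J^{m-1}\nn\,(z)^2=\nn^{3m-2}(z)^2 .\]
Also $J^m\subseteq\nn^{3m}$. The only remaining bidegrees are $(3m,0)$ and $(3m-1,1)$. There the components of $J^m$ are $(C_3)^m$, meaning the span of the products of $m$ elements of $C_3$, and $(C_3)^{m-1}D_2$. By \eqref{eq2} we obtain the equality of vector spaces
\begin{equation}\label{eq3}
J^m=(C_3)^m+D_{3m-1}+\nn^{3m-2}(z)^2+\nn^{3m+1}.
\end{equation}

\smallskip
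{\it Step 3: contraction.} Let $R=A[x,z]$ and $I_0=J\cap R$. The powers of $J$ are $\nn$-primary. Hence $I_0$ is primary to $(x,z)R$ and $I_0^{(m)}=J^m\cap R$. As an $A$-module, $R/I_0^{(m)}$ is the direct sum of its finitely many nonzero bigraded pieces. By \eqref{eq3} these are free, except perhaps in bidegrees $(3m,0)$ and $(3m-1,1)$.

The maps $p_i$ are defined over $K(a)$, hence so is the subspace $(C_3)^m$. Thus the piece of bidegree $(3m,0)$ is obtained by extension of scalars from a finitely generated torsion-free $K[a]$-module, and it is free too.

The piece of bidegree $(3m-1,1)$ is mapped by $\Theta$ isomorphically onto
\[E=\sum_\rho p_\rho\big(A[x]_{3m-1}\big)\,c_\rho\ \subseteq\ F=A[y]^s_{3m}.\]
The added pairs contribute exactly $aF$ to this sum. Modulo $a$, the module $p_\rho(A[x]_{3m-1})$ becomes $B[Y_\rho]_{3m-1}$. So $F/E\cong M(3m)$. If this module is nonzero, its projective dimension over $A$ is $\pd_BM(3m)+1$. If it is zero, then $E=F$. In both cases
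\begin{equation}\label{eq4}
\pd_A R/I_0^{(m)}=\pd_AE=\pd_BM(3m).
\end{equation}

\smallskip
{\it Step 4: the grading.} Give $x_{0j}$ weight $1$, give $x_{\rho j}$ weight $2$ for $\rho\geq1$, and give $z_\rho$ the weight of $c_\rho$, which is positive. Then the $p_i$ and $\Theta$ preserve weights, so $C_3$ and $D_2$ are spanned by weighted homogeneous elements of $R$. These elements and $(z)^2(x,z)$ generate a weighted homogeneous ideal of $R$. It has $(x,z)R$ as a minimal prime, with primary component $I_0$. Hence $I_0$ is weighted homogeneous.

Let $S=A[x',z']$ be standard graded. Embed $R$ in $S$ by sending each variable $x_{ij}$ or $z_\rho$ of weight $w$ to the $w$th power of the corresponding variable $x'_{ij}$ or $z'_\rho$. Then $I=I_0S$ is homogeneous with radical $(x',z')$, and $S$ is a free $R$-module of finite rank. So $S/I_0^{(m)}S$ is a direct sum of copies of $R/I_0^{(m)}$, and in particular it is torsion-free over $A$. It follows that $I_0^{(m)}S$ is the contraction of $J^mL[x',z']$. Thus $I$ is primary and $I^{(m)}=I_0^{(m)}S$. Finally $S/I^{(m)}$ is a finite graded $A$-module of dimension $n+1$, and the statement follows from \eqref{eq4} and the Auslander--Buchsbaum formula.
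\end{proof}

To produce useful systems we use counter machines in which the total content of the counters never changes. A {\it machine} has $l$ registers, each containing some tokens, and finitely many states, some of which are terminal. Every other state $q$ carries an instruction $(i,j,q',q'')$ with $i\neq j$. It means: if register $i$ is not empty, move one token from it to register $j$ and go to $q'$; otherwise go to $q''$. A {\it configuration} is a pair $(q,\alpha)$, where $q$ is a state and $\alpha\in\NN^l$ lists the contents of the registers.

Take one basis vector $e_q$ for each state, and identify $(q,\alpha)$ with $y^\alpha e_q$. To the above instruction we attach the pairs
\begin{equation}\label{eq5}
\big(y_ie_q-y_je_{q'},\ y\big)\qquad\text{and}\qquad\big(y_k(e_q-e_{q''}),\ y\setminus\{y_i\}\big)\quad\text{for }k\neq i .
\end{equation}
They are homogeneous if $q$, $q'$ and $q''$ have the same weight. In degree $N\geq1$ the resulting relations say exactly that each nonterminal configuration with $N$ tokens equals its successor. So for the system \eqref{eq5}, the module $M(N)$ is free on the classes of the equivalence relation generated by the steps of the machine. The end of a run is not changed by making one step. Hence {\it a class contains at most one terminal configuration, and if it contains one, the run from each of its members ends there.}

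The next lemma is a variant of the simulation of Turing machines by counter machines \cite{FMR}. We give the proof because our machines cannot create tokens.

\begin{lemma}\label{simulation}
Let $\psi$ be a partial map from $\NN^k$ to itself with $|\psi(\alpha)|=|\alpha|$, where $|\alpha|=\sum_i\alpha_i$. Suppose that $\psi$ and its domain are computable in space $O(\log(|\alpha|+2))$. For every large $l$ there is a machine with $l$ registers, a state $\mathrm{start}$ and terminal states $\mathrm{out}$ and $\mathrm{null}$, with the following property. The run from $(\mathrm{start},\alpha)$ ends at $(\mathrm{out},\psi(\alpha))$ if $\alpha\in\NN^k\times\{0\}$ is in the domain of $\psi$, and it ends in the state $\mathrm{null}$ for every other $\alpha\in\NN^l$.
\end{lemma}

\begin{proof}
The machine first checks that the last $l-k$ registers are empty. Let $N=|\alpha|$, and let $N_0$ be a large constant. By moving at most $N_0$ tokens and putting them back, the machine finds out whether $N<N_0$. In that case it has learned $\alpha$, and it produces the answer from a finite table.

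Suppose $N\geq N_0$, and use one empty register as a reservoir. By taking tokens from the reservoir and returning them to it, the machine can run any ordinary counter program (increments, decrements and zero tests) whose counters never hold more than $N$ tokens altogether. With a scratch counter, such a program can copy, add, double, and halve with remainder. We start by replacing each $\alpha_i$ with $\lfloor\alpha_i/8\rfloor$, keeping the remainders in the state. This leaves room to copy the sum of these numbers. Counting how often the copy can be halved, we compute an integer $\lambda=\frac12\log_2N+O(1)$.

A binary tape of length $O(\log N)$ splits into a fixed number of blocks of length $\lambda$. We store each block in a counter, as an integer of size $O(\sqrt N)$, and we use further counters for the position of the head. Reading or changing a cell takes halvings, doublings and additions of integers of size $O(\sqrt N)$. If $N_0$ is large, there are enough tokens for all this. The program now transfers the digits of $\alpha$ to the tape by repeated halving, and simulates the Turing machine for $\psi$. If $\alpha$ is not in the domain, it stops in the state $\mathrm{null}$. Otherwise it loads $\lfloor\psi(\alpha)_i/2\rfloor$ into register $i$ by repeated doubling, and keeps the last binary digits in the state. Finally it empties the auxiliary counters, doubles once more and adds the last digits. This uses exactly the $N$ tokens.
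\end{proof}

Call a uniform sequence of matrices over $B$ {\it graded} if each row and each column has a degree, taken from a fixed finite subset of $\NN$ and computable in logarithmic space, such that every entry is homogeneous of degree equal to the degree of its column minus the degree of its row.

\begin{prop}\label{universal}
For every graded uniform sequence $(P_m)$ of matrices over $B$ there is a system such that, for all $m\geq1$, the module $M(3m)$ is the direct sum of $\coker P_m$ and a free module.
\end{prop}

\begin{proof}
We first change the presentation of $\coker P_m$. For each relation $\sum_{i=1}^t\gamma_ig_i=0$ among the generators $g_i$, introduce new generators $h_0,\dots,h_t$ having the degree of that relation. Replace the relation by
\[h_0=0,\qquad h_i-h_{i-1}-\gamma_ig_i=0\quad(1\leq i\leq t),\qquad h_t=0.\]
The new presentation is still graded and uniform, and each relation has at most three terms. The {\it type} of a relation is the list of the pairs $(\gamma_\nu,d_\nu)$, where $\gamma_\nu$ is its $\nu$th nonzero coefficient and $d_\nu$ is the degree of the corresponding generator. Only finitely many types occur as $m$ varies.

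Choose $k$ so large that, for every $m\geq1$, the set $\{\alpha\in\NN^k:|\alpha|=3m\}$ has at least as many elements as there are generators, and at least as many as there are relations. Label the $i$th generator, and likewise the $i$th relation, by the $i$th element of this set in lexicographic order. By enumeration, one passes between numbers and labels in logarithmic space. For a type $\tau$ and a position $\nu$, let $\psi_{\tau\nu}$ send the label of a relation of type $\tau$ to the label of its $\nu$th generator, and let it be undefined elsewhere.

Lemma \ref{simulation} gives machines for the maps $\psi_{\tau\nu}$. We may assume that they have the same number $l$ of registers and disjoint sets of states. Give weight $d_\nu$ to all the states of the machine for $\psi_{\tau\nu}$, and call its initial state $q_{\tau\nu}$. For each $d$, merge all the states $\mathrm{out}$ of weight $d$ into one state $\mathrm{out}_d$. The result is a single machine. Our system consists of its pairs \eqref{eq5} and, for $1\leq j\leq l$, of the pairs
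\[\big(y_je_q,\ y\big)\ \text{ for each null state }q,\qquad \Big(y_j\sum_\nu\gamma_\nu e_{q_{\tau\nu}},\ y\Big)\ \text{ for each type }\tau .\]
All of them are weighted homogeneous.

Let us compute $M(3m)$. The pairs \eqref{eq5} leave the free module on the classes of configurations. The pairs of the first new kind kill the classes whose runs end in a null state. Identify a generator of degree $d$ and label $\beta$ with the class of $(\mathrm{out}_d,\beta)$. Distinct generators give distinct classes. The pairs of the second new kind impose the relation
\[\sum_\nu\gamma_\nu\,[q_{\tau\nu},\alpha]=0\]
for each type $\tau$ and each $\alpha\in\NN^l$ with $|\alpha|=3m$. If $\alpha$ labels a relation of type $\tau$, this is that relation. Otherwise all its terms are already zero. So $M(3m)$ is the direct sum of $\coker P_m$ and the free module on the remaining classes.
\end{proof}

We can now prove Theorem \ref{main}.

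\begin{proof}
{\it If-part.} Put $n=d-1$ and $B=K[b_1,\dots,b_n]$. Fix $j$ with $1\leq j\leq n$ and set $t=n+1-j$. Let $U=U_m$, $V=V_m$ and $T=T_m$ be matrices testing the set $\{m:\phi(m)\geq j+1\}$. Let $P_{m,j}$ be the matrix over $B$ of the map
\[(\xi_1,\dots,\xi_t,\zeta)\longmapsto\Big(U\xi_1,\ \dots,\ U\xi_t,\ \sum_{i=1}^tb_iV\xi_i+T\zeta\Big).\]
Give degree $1$ to the columns of the $\xi_i$ and to the rows of the first $t$ blocks, and degree $0$ to the other rows and columns. Then $(P_{m,j})_m$ is a graded uniform sequence.

To find the cokernel, choose a vector space complement $G$ of $\ker U$. The columns with $\xi_i\in G$ project isomorphically onto $(\im U)^t\otimes_K B$, so they just eliminate those generators. The other columns lie in the last block, where they span $(b_1,\dots,b_t)V(\ker U)+\im T$ over $B$. Hence $\coker P_{m,j}$ is the direct sum of a free module and of
\[\big(B/(b_1,\dots,b_t)\big)^\delta,\qquad\text{where }\ \delta=\dim_K\frac{V(\ker U)+\im T}{\im T}.\]
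Its projective dimension is therefore $n+1-j$ if $\phi(m)\leq j$, and $0$ otherwise. Let $P_m$ be the direct sum of $P_{m,1},\dots,P_{m,n}$. Since $1\leq\phi(m)\leq n+1$, we get
\[\pd_B\coker P_m=n+1-\phi(m).\]
Propositions \ref{universal} and \ref{thekey} now give a primary ideal $I$ of the required form with $\depth S/I^{(m)}=\phi(m)$ for all $m\geq1$.

\smallskip
{\it Only if-part.} Let $S=K[x_1,\dots,x_n]$ and $I=(f_1,\dots,f_r)$ with the $f_k$ homogeneous. The depth is at most $n$. So we have to show that $\{m:\depth S/I^{(m)}\geq j\}$ is $K$-testable for $1\leq j\leq n$.

The $W$-torsion of the noetherian ring $\bigoplus_kI^k/I^{k+1}$ is a finitely generated bigraded ideal. Its annihilator in $S$ is therefore a homogeneous ideal meeting $W$. By homogeneous prime avoidance, this annihilator contains a homogeneous $f\in W$, possibly $f=1$. If $g\in I^{(m)}\cap I^k$ with $k<m$, then the class of $g$ in $I^k/I^{k+1}$ is $W$-torsion, so $fg\in I^{k+1}$. It follows that
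\[I^{(m)}=I^m:f^m.\]
Thus there is an exact sequence
\[0\longrightarrow (S/I^{(m)})(-m\deg f)\longrightarrow S/I^m\longrightarrow S/(I^m,f^m)\longrightarrow0 .\]
Over any field, an ideal generated in degrees at most $e$ in $n\geq2$ variables has regularity at most $(2e)^{2^{n-2}}$, see \cite{CS}; the case $n=1$ is trivial. The ideals $I^m$ and $(I^m,f^m)$ are generated in degrees $O(m)$. Hence the regularity of $S/I^{(m)}$ is at most $\Delta(m)=c(m+1)^c$ for some positive integer $c$.

Let $(\KK_\bullet,\partial)$ be the Koszul complex of $x_1,\dots,x_n$ over $S$, and put $i=n-j+1$. We have $\depth S/I^{(m)}\geq j$ if and only if $H_i(\KK_\bullet\otimes S/I^{(m)})=0$. By the above, this vanishing is equivalent to the following condition.

\smallskip
\noindent$(*)$ {\it For every $u\in\KK_i$ with coefficients of degree at most $\Delta(m)$ such that $f^m\partial u\in I^m\KK_{i-1}$, there is $v\in\KK_{i+1}$ such that $f^m(u-\partial v)\in I^m\KK_i$.}
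\smallskip

It remains to express the condition $f^mg\in I^m$ by linear equations whose coefficients do not grow with $m$. Introduce unknown polynomials $g_0,\dots,g_m$ and $h_\alpha$, for $\alpha\in\NN^r$ with $|\alpha|\leq m$. Let $\epsilon_1,\dots,\epsilon_r$ be the unit vectors. Let $\ell(\alpha)$ be the last index of a nonzero entry of $\alpha$, with $\ell(0)=1$. Consider the equations
\begin{equation}\label{eq6}
\begin{gathered}
g_0=g,\qquad g_{k+1}=fg_k\quad(0\leq k<m),\qquad g_m=h_0,\\
h_\alpha=\sum_{k\geq\ell(\alpha)}f_k\,h_{\alpha+\epsilon_k}\quad(|\alpha|<m).
\end{gathered}
\end{equation}
Every nonzero $\beta\in\NN^r$ is uniquely of the form $\alpha+\epsilon_k$ with $k\geq\ell(\alpha)$. So eliminating the intermediate unknowns turns \eqref{eq6} into $f^mg=\sum_{|\alpha|=m}f_1^{\alpha_1}\cdots f_r^{\alpha_r}h_\alpha$. Hence \eqref{eq6} is solvable if and only if $f^mg\in I^m$.

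Apply this to each coefficient of $\partial u$ and of $u-\partial v$. By homogeneity we may bound the degrees of $v$ and of all the auxiliary unknowns by $\Delta(m)+1+m\deg f$. Now compare the coefficients of the monomials in $x$. The hypothesis of $(*)$ becomes a linear system $U_m\xi=0$, where $\xi$ lists the coefficients of $u$ and of the auxiliary unknowns for $\partial u$. The conclusion becomes the solvability of a system $T_m\zeta=V_m\xi$, where $\zeta$ lists the coefficients of $v$ and of the auxiliary unknowns for $u-\partial v$. The rows and columns of these matrices are indexed by tuples of fixed length of integers bounded by a polynomial in $m$. Up to sign, each entry is $0$, $1$, or a coefficient of one of $f,f_1,\dots,f_r$, and it is found by adding and comparing the entries of the two tuples. So the three sequences are uniform, and $(*)$ says exactly that $V_m(\ker U_m)\subseteq\im T_m$.
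\end{proof}

We conclude with two consequences for the Cohen--Macaulay property. An unmixed ideal with $\dim S/I\leq1$ has only Cohen--Macaulay symbolic powers, so the dimension in both statements is the smallest possible.

\begin{corollary}\label{locus}
For a set $X\subseteq\NN_{\geq1}$ the following are equivalent.
\begin{itemize}
\item[(i)] There is a homogeneous ideal $I$ over $K$ such that $S/I^{(m)}$ is Cohen--Macaulay exactly for $m\in X$.
\item[(ii)] There is such an ideal which is primary and has $\dim S/I=2$.
\item[(iii)] $X$ is $K$-testable.
\end{itemize}
\end{corollary}

\begin{proof}
Clearly (ii) implies (i). The only if-part above applies to every proper homogeneous ideal, and $\dim S/I^{(m)}$ does not depend on $m$. So (i) implies (iii). If (iii) holds, apply Theorem \ref{main} with $d=2$ to the function equal to $2$ on $X$ and to $1$ elsewhere.
\end{proof}

\begin{example}
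The primes, the squares and the powers of $2$ are recognized in logarithmic space, the first two by trial division and by multiplication. By Remark \ref{logspace}, each of these sets is the set of Cohen--Macaulay exponents of some primary ideal, over any field. None of the corresponding depth functions is eventually periodic, which settles the question left open in \cite{NT}. The set of the $m$ for which $2m+2$ is a sum of two primes is also recognized in logarithmic space. It yields an ideal whose symbolic powers are all Cohen--Macaulay if and only if Goldbach's conjecture holds.
\end{example}

\begin{corollary}\label{undec}
Let $K$ be $\mathbb Q$ or $\mathbb F_p$. There is no algorithm which, given generators of a homogeneous primary ideal $I\subseteq S$ with $\dim S/I=2$, decides whether $S/I^{(m)}$ is Cohen--Macaulay for all $m\geq1$.
\end{corollary}

\begin{proof}
By Minsky \cite{Mi}, no algorithm decides whether a counter program started with empty counters halts. We turn such a program into a machine by adding two registers: a reservoir, which is register $1$, and a clock. Increments take a token from the reservoir and decrements return one to it. Before each step of the program, a token is moved from the reservoir to the clock. If a token is needed and the reservoir has none, the machine stops in a state $\mathrm{empty}$. If the program halts, the machine stops in a state $\mathrm{halt}$.

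Consider the run from $(\mathrm{start},(N,0,\dots,0))$. If the program does not halt, this run ends in the state $\mathrm{empty}$ for every $N$. If the program halts, the run ends in the state $\mathrm{halt}$ for all large $N$.

Let $B=K[b]$ and give weight $0$ to all the states. Take the system formed by the pairs \eqref{eq5}, the pairs $(y_je_{\mathrm{empty}},\,y)$ for all $j$, and the pair
\[\big(b\,y_1e_{\mathrm{start}},\ \{y_1\}\big).\]
In degree $N$ the last pair imposes the single relation $b\,y_1^Ne_{\mathrm{start}}=0$. So $M(N)$ is free if the above run ends in the state $\mathrm{empty}$, and otherwise it has a direct summand $B/(b)$. Hence the ideal $I$ of Proposition \ref{thekey} has only Cohen--Macaulay symbolic powers if and only if the program does not halt. Finally, $I$ can be computed from the program: generators of $J$ are found by linear algebra over $K(a,b)$, and the contraction $J\cap R$ by Gr\"obner bases \cite{GTZ}.
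\end{proof}

\begin{remark}
For each single $m$ one can decide whether $S/I^{(m)}$ is Cohen--Macaulay. So Corollary \ref{undec} shows that the first exponent at which the property fails is not bounded by any computable function of the generators of $I$. For Stanley--Reisner ideals it is at most $3$, by \cite{TT}.
\end{remark}

\begin{remark}
The ideals of Proposition \ref{thekey} are not radical, and the construction uses this in an essential way. We do not know whether the symbolic depth function of a radical ideal must be eventually periodic, nor whether Corollary \ref{undec} holds for radical ideals.
\end{remark}

\end{document}
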